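\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\Vol{\operatorname{Vol}}
\def\Re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\dd{\mathsf{d}}

\title[The KLV partition function beyond geometric triangulations]{The Kashaev--Luo--Vartanov Partition Function\\ beyond Geometric Triangulations:\\ A topological invariant and its asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Kashaev--Luo--Vartanov (KLV) partition function to a class of ideal triangulations that need not carry angle structures. The extension is a squared norm and is invariant under 2--3 moves within the class. From it we obtain a topological invariant of every oriented cusped hyperbolic 3-manifold, computed by any member of a canonical family of triangulations, geometric or not. We prove the volume conjecture for this invariant, with a full asymptotic expansion and an explicit leading constant. We also extend Wong's asymptotic formula from geometric triangulations to partially flat ones and their small deformations. As an application, Casson's volume inequality holds on the whole canonical family.
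\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Kashaev, Luo and Vartanov \cite{KLV} attach a state integral $W_b(X,\alpha)$ to an ideal triangulation $X$ with positive dihedral angles $\alpha$. It is unchanged by 3--2 moves as long as all angles stay positive. Wong \cite[Theorems 1.1 and 1.4]{W} showed that $W_b(X,\alpha)$ is the squared norm of a function of Reshetikhin--Turaev type. He also found its asymptotics, up to a combinatorial normalization, when $\alpha$ has the peripheral holonomy of a positively oriented solution of Thurston's equations. The answer involves the volume and the adjoint Reidemeister torsion.

That formula is a statement about one geometric triangulation. It does not apply when tetrahedra are flat or negatively oriented, and the quantity it estimates was not known to define an invariant of the manifold. These limitations are related. The Pachner paths that one can construct between geometric triangulations pass through flat tetrahedra, and there may then be no angle structure to make the integral converge. Independence of the triangulation is also left open for the related state integrals of cusped manifolds in \cite{LMSWY2} and \cite{Ha2}. For manifolds with geodesic boundary, an invariant was obtained in \cite{LMSWY1} from Kojima's decomposition.

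In this paper we continue $W_b$ analytically far enough in the angles to pass through flat and negatively oriented tetrahedra. Meromorphic continuation in the angles has been used for related integrals in \cite{AK,GK}. What we need in addition is a domain free of poles that contains the relevant points with all edge angles equal to $2\pi$. With this in hand we follow the route by which Garoufalidis, Hodgson, Rubinstein and Segerman \cite{GHRS} made the 3D index an invariant, using subdivisions of the Epstein--Penner decomposition.

\subsection{Main results}
Let $M$ be an oriented complete hyperbolic 3-manifold of finite volume with $k\geq1$ cusps, and let $\TT$ be the union of the cusp tori. Let $X$ be an ideal triangulation of $M$ with $N$ tetrahedra. A \emph{quad} is a pair of opposite edges of a tetrahedron, and a \emph{quad type} is a choice of one quad in each tetrahedron. A \emph{generalized angle structure} assigns real numbers to the quads, with sum $\pi$ in each tetrahedron and $2\pi$ around each edge. It has an angular holonomy $\theta\in H^1(\TT;\RR)$. It is an \emph{angle structure} if all its entries are positive.

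\begin{definition}
We say that $X$ is \emph{admissible at} $\theta$ if, for every quad type, some generalized angle structure with holonomy $\theta$ is positive on the chosen quads. The set of such $\theta$ is denoted by $\Theta(X)$.
\end{definition}

The set $\Theta(X)$ is open and convex, and it contains the holonomy of every angle structure. Admissibility is the notion of index structure from \cite{GHRS} with the holonomy prescribed.

\begin{theorem}\label{thmext}
Let $b>0$. Analytic continuation in the angles defines a holomorphic function $W_b(X;\cdot)$ on $\Theta(X)+iH^1(\TT;\RR)$ with the following properties.
\begin{enumerate}
\item If $\alpha$ is an angle structure with holonomy $\theta$, then $W_b(X;\theta)=W_b(X,\alpha)$.
\item For $\theta\in\Theta(X)$ we have $W_b(X;\theta)=\|J_b(X;\theta)\|^2_{L^2}$, where $J_b(X;\theta)$ is the Schwartz function on $\RR^k$ constructed in Section \ref{secext}.
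\item If $X$ and $X'$ differ by a 2--3 move and $\theta\in\Theta(X)\cap\Theta(X')$, then $W_b(X;\theta)=W_b(X';\theta)$. Moreover $J_b(X;\theta)$ and $J_b(X';\theta)$ agree up to a constant of modulus one.
\end{enumerate}
\end{theorem}

A generalized angle structure $\alpha$ is \emph{partially flat} if in each tetrahedron the angles are either all positive or equal to $\pi,0,0$. Its volume is $\Vol(\alpha)=\sum_q\Lambda(\alpha_q)$, where $\Lambda$ is the Lobachevsky function. A \emph{realization} of $\alpha$ is a solution $\mathbf z\in(\CC\setminus\{0,1\})^N$ of the edge equations whose arguments are $\alpha$.

For any solution $\mathbf z$, let $\Vol(\mathbf z)=\sum_TD(z_T)$, where $D$ is the Bloch--Wigner function. Choose a basis $(m_j,l_j)$ on each cusp torus, with logarithmic holonomies $(u_j,v_j)$. We orient it so that the cusp shape $\partial v_j/\partial u_j$ of the complete structure has positive imaginary part. Let $\tau(\mathbf z)$ be the Dimofte--Garoufalidis 1-loop invariant for the curves $\boldsymbol m=(m_1,\dots,m_k)$. When $\tau(\mathbf z)\ne0$, the $u_j$ are local coordinates on the set of solutions, and we put $\Omega(\mathbf z)=(\partial v_i/\partial u_j)$.

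\begin{theorem}\label{thmasym}
Let $\alpha^0$ be a partially flat angle structure on $X$ with holonomy $\theta_0\in\Theta(X)$.
\begin{enumerate}
\item We have $\limsup_{b\to0}\pi b^2\log W_b(X;\theta_0)\le-\Vol(\alpha^0)$. The inequality is strict if $\alpha^0$ has no realization.
\item Suppose that $\alpha^0$ has exactly one realization $\mathbf z^0$, that $\tau(\mathbf z^0)\neq0$, and that $\det\im\Omega(\mathbf z^0)\ne0$. For $\theta$ near $\theta_0$ there is a unique solution $\mathbf z=\mathbf z(\theta)$ near $\mathbf z^0$ with angular holonomy $\theta$. As $b\to0$, uniformly in $\theta$, there is an asymptotic expansion
\begin{equation}\label{mainformula}
W_b(X;\theta)\sim
\frac{\exp\Big(-\frac{\Vol(\mathbf z)}{\pi b^2}+\frac1{2\pi}\sum_{j=1}^k\im(\overline{u_j}v_j)\Big)}{|\tau(\mathbf z)|\sqrt{|\det\im\Omega(\mathbf z)|}}
\Big(1+\sum_{n\geq1}c_n(\theta)b^{2n}\Big).
\end{equation}
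\item The hypotheses of \textup{(2)} hold if $\alpha^0$ has a realization that is positively oriented, or one that gives the complete structure.
\end{enumerate}
\end{theorem}

The positively oriented case of \eqref{mainformula} is Wong's formula, now with the normalization determined. The denominator first appeared in \cite{HKS}. When $\mathbf z^0$ has flat tetrahedra, the nearby solutions $\mathbf z(\theta)$ may have negatively oriented ones. For Teichm\"uller TQFT, flat tetrahedra were treated in \cite{W2} under a combinatorial hypothesis on the triangulation.

Consider the graph whose vertices are the triangulations of $M$ admissible at $0$, up to isotopy, and whose edges are 2--3 moves. In Section \ref{seccan} we show that the Epstein--Penner decomposition singles out one component $\mathcal C(M)$ of this graph. It contains a geometric triangulation, and it always contains non-geometric ones (Remark \ref{nongeom}).

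\begin{theorem}\label{thminv}
For $X,X'\in\mathcal C(M)$, the functions $W_b(X;\cdot)$ and $W_b(X';\cdot)$ agree on $\Theta(X)\cap\Theta(X')$. They define a topological invariant $W_b(M;\theta)$ of the oriented manifold $M$. Formula \eqref{mainformula} holds for this invariant when $\theta$ is near $0$. In particular, for every $X\in\mathcal C(M)$,
\[
W_b(X;0)=W_b(M;0)=\frac{e^{-\Vol(M)/\pi b^2}}{|\mathrm{Tor}(M,\rho_0,\boldsymbol m)|\,\prod_{j=1}^k\sqrt{\im\sigma_j}}\,\big(1+O(b^2)\big),
\]
where $\rho_0$ is the discrete faithful representation, $\mathrm{Tor}$ is the adjoint twisted Reidemeister torsion, and $\sigma_1,\dots,\sigma_k$ are the cusp shapes.
\end{theorem}

Casson conjectured that the volume of an angle structure on any ideal triangulation of $M$ is at most $\Vol(M)$; see \cite{FG}. We obtain this on $\mathcal C(M)$, together with bounds on the partition function for all angle structures.

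\begin{corollary}\label{corcasson}
For $X\in\mathcal C(M)$ and every angle structure $\alpha$ on $X$,
\[
-\Vol(M)\le\liminf_{b\to0}\pi b^2\log W_b(X,\alpha)\le\limsup_{b\to0}\pi b^2\log W_b(X,\alpha)\le-\Vol(\alpha).
\]
Hence $\Vol(\alpha)\le\Vol(M)$, with equality only if $\alpha$ is realized by the complete structure.
\end{corollary}

\begin{remark}
One would like Theorem \ref{thminv} for every triangulation that carries an angle structure. We do not prove this, and we do not know whether $\mathcal C(M)$ contains every geometric triangulation. If the graph above is connected, our results apply to all triangulations admissible at $0$. The corresponding connectivity question for 1-efficient triangulations is open; see \cite{GHHR,Ha1}.
\end{remark}

\subsection{Outline of the paper}
Section \ref{secprelim} fixes notation and collects known results. Theorem \ref{thmext} is proved in Section \ref{secext}. The class $\mathcal C(M)$ is constructed in Section \ref{seccan}. Theorems \ref{thmasym} and \ref{thminv} and Corollary \ref{corcasson} are proved in Section \ref{secasym}.

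\section{Preliminary}\label{secprelim}

\subsection{Neumann--Zagier data}
In each tetrahedron we number the quads $1,2,3$ cyclically, so that they carry the shapes $z$, $z'=1/(1-z)$ and $z''=1-1/z$. Let $\mathcal P$ be the affine space of real functions on the quads with sum $\pi$ in each tetrahedron. No condition is imposed at the edges. Let $V$ be the vector space of functions with sum $0$ in each tetrahedron. It has the symplectic form
\[
\omega(y,y')=\sum_T(y_1y_2'-y_2y_1'),
\]
which is unchanged by cyclic renumbering. For a function $x$ on the quads, define $\dd x\in V$ on each tetrahedron by $\dd x=(x_2-x_3,\,x_3-x_1,\,x_1-x_2)$. Then
\begin{equation}\label{pairing}
\omega(\dd x,y)=x\cdot y\qquad(y\in V).
\end{equation}

Let $E$ be the set of edges. For $s\in\RR^E$, let $\tilde s$ assign to each quad the sum of $s$ over its two edges, and put $Y(s)=\dd\tilde s$. Let $L$ be the image of $Y$, and let $C:\RR^k\to\RR^E$ be the cusp--edge incidence matrix. For a peripheral curve $\gamma$, let $G_\gamma$ count the corners on its left minus those on its right, and put $Y_\gamma=\dd G_\gamma$. We use the following results of Neumann and Zagier \cite{NZ,N}.
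\begin{itemize}
\item The kernel of $Y$ is $C\RR^k$, and $L$ is isotropic of dimension $N-k$.
\item The symplectic complement $L^\omega$ is spanned by $L$ and the $Y_{m_j},Y_{l_j}$. We have $\omega(Y_{m_j},Y_{l_j})=2$, and the other pairs among these vectors are $\omega$-orthogonal.
\item There is an integer vector $f$, called a strong flattening, such that $\pi f$ is a generalized angle structure with zero holonomy.
\end{itemize}
By \eqref{pairing}, $L^\omega$ consists of the $y\in V$ with sum zero around each edge. The holonomy $y(\gamma)=\omega(Y_\gamma,y)$ identifies $L^\omega/L$ with $H^1(\TT;\RR)$, and
\begin{equation}\label{boundaryform}
\omega(y,y')=\frac12\sum_{j}\big(y(m_j)y'(l_j)-y(l_j)y'(m_j)\big)\qquad(y,y'\in L^\omega).
\end{equation}
The generalized angle structures form the affine space $\pi f+L^\omega$. Those with a given holonomy form one coset of $L$.

Given shapes $\mathbf z$, we write $Z=(\log z,\log z',\log z'')$, with branches chosen so that $\im Z\in\mathcal P$. The edge equations say that $\Re Z\in L^\omega$ and that $\im Z$ is a generalized angle structure. A tetrahedron with positive angles $\alpha$ has $Z=\dd\log\sin\alpha+i\alpha$.

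\subsection{The KLV partition function}
Let $Q=b+b^{-1}$. The double sine function is defined for $0<\Re x<Q$ by
\begin{equation}\label{Sb}
\log S_b(x)=\int_0^\infty\left(\frac{\sinh((Q/2-x)t)}{2\sinh(bt/2)\sinh(t/2b)}-\frac{Q-2x}{t}\right)\frac{dt}t.
\end{equation}
It is the hyperbolic gamma function of \cite{KLV} with periods $b$ and $b^{-1}$. It extends meromorphically to $\CC$, with all poles in $(-\infty,0]$. Locally uniformly in $a\in\RR$,
\begin{equation}\label{Sbgrowth}
S_b(a+it)=O\big(e^{-\pi(Q/2-a)|t|}\big)\qquad(|t|\ge1).
\end{equation}
We also need the integral analogue of Ramanujan's summation formula; see \cite[Section 4]{KLV}. If $x_1+x_2+x_3=Q$ and all $\Re x_q>0$, then
\begin{equation}\label{fourier}
S_b(x_1)S_b(x_2)S_b(x_3)=\int_\RR S_b\Big(\frac{x_1}2+it\Big)S_b\Big(\frac{x_1}2-it\Big)e^{\pi t(x_2-x_3)}\,dt.
\end{equation}

The gauge fixing of \cite{KLV} amounts to integrating over $\RR^E/C\RR^k$ with the quotient measure. We transport this measure to $L$ by $Y$. Explicitly, choose $s_1,\dots,s_{N-k}\in\RR^E$ with $\det(s_1,\dots,s_{N-k},C)=\pm1$. Then the basis $\ell_i=Y(s_i)$ of $L$ has unit volume. For positive $\alpha\in\mathcal P$, the partition function is
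\begin{equation}\label{KLV}
W_b(X,\alpha)=\int_L\prod_qS_b\Big(\frac Q\pi\alpha_q+iy_q\Big)\,dy.
\end{equation}

Suppose that $X'$ is obtained from $X$ by a 2--3 move with new edge $e$. Let $\mathcal P_e\subset\mathcal P(X')$ be the affine subspace on which the angle sum at $e$ is $2\pi$. Write the angles of the three new tetrahedra in cyclic order as $(\pi-a_i-c_i,\,a_i,\,c_i)$, the first being at $e$. Adding angles gives an affine surjection $\mathrm{pr}:\mathcal P_e\to\mathcal P(X)$. It assigns to the two old tetrahedra the six angles $a_i+c_j$ with $i\ne j$. It preserves the angle sums at the old edges and the holonomy of generalized angle structures.

\begin{theorem}[{\cite[Theorem 1]{KLV}}]\label{KLVthm}
The integral \eqref{KLV} converges absolutely. For positive $\alpha\in\mathcal P_e$ we have $W_b(X',\alpha)=W_b(X,\mathrm{pr}\,\alpha)$.
\end{theorem}

We extend $\Lambda$ holomorphically to the strip $0<\Re x<\pi$, so that $\Lambda'(x)=-\log(2\sin x)$.

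\begin{lemma}\label{semiclassical}
On each closed substrip of $0<\Re x<\pi$,
\[
\log S_b\Big(\frac x{\pi b}+\frac b2\Big)=-\frac{\Lambda(x)}{\pi b^2}+O\big(b^2(1+|x|)\big).
\]
The error has a locally uniform asymptotic expansion in powers of $b^2$.
\end{lemma}

\begin{proof}
Put $\kappa=1-2x/\pi$ and $t=2bw$ in \eqref{Sb}. The left side becomes
\[
\frac1{b^2}\int_0^\infty\left(\frac{\sinh\kappa w}{2w\sinh w}\cdot\frac{b^2w}{\sinh b^2w}-\frac\kappa{2w}\right)\frac{dw}w.
\]
With $b^2w/\sinh b^2w$ replaced by $1$, the integral is the classical representation of $-\Lambda(x)/\pi$. The function $s/\sinh s$ is even and has bounded derivatives on $\RR$, and $|\sinh\kappa w|\le|\kappa|w\cosh(w\Re\kappa)$. Both claims now follow from Taylor's formula.
\end{proof}

\subsection{The 1-loop invariant}
The vector $\nu_T=(z_T'',-1,1/z_T)\in V_\CC$, supported on $T$, spans the tangent line to the curve $z_T\mapsto Z$. Let $\mathcal K(\mathbf z)$ be the $N\times N$ matrix with entries $\omega(y,\nu_T)$, where $y$ runs through $\ell_1,\dots,\ell_{N-k},Y_{m_1},\dots,Y_{m_k}$. The 1-loop invariant of \cite{DG} is
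\begin{equation}\label{tau}
\tau(\mathbf z)=\pm\det\mathcal K(\mathbf z)\prod_Tz_T^{f_3}(z_T'')^{-f_1}.
\end{equation}
The normalization agrees with the bordered determinant in \cite{MW}, as one sees by multiplying its edge rows by $(s_1,\dots,s_{N-k},C)^{\!\top}$. If $\det\mathcal K\neq0$, the matrix $\Omega$ is characterized by
\begin{equation}\label{Omega}
\omega(Y_{l_i},\dot Z)=\sum_j\Omega_{ij}\,\omega(Y_{m_j},\dot Z)\qquad\text{for all }\dot Z\in L^\omega_\CC\cap\operatorname{span}\{\nu_T\}.
\end{equation}
These definitions make sense even when $\mathbf z$ does not solve the edge equations.

Ming and Wu \cite[Theorem 1.1]{MW} proved that $\tau(\mathbf z)=\pm\mathrm{Tor}(M,\rho,\boldsymbol m)$, provided that $X$ carries shapes giving $\rho_0$ and that the representation $\rho$ of the solution $\mathbf z$ is $\boldsymbol m$-regular. The representation $\rho_0$ is $\boldsymbol m$-regular and has nonzero torsion \cite{P}. We will also use volume rigidity \cite{Fr}: every solution satisfies $\Vol(\mathbf z)\le\Vol(M)$, with equality only for the shapes of the complete structure.

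\begin{lemma}\label{hessian}
Let $\alpha\in\mathcal P$ be positive, with shapes $\mathbf z$, and let $H(y,y')=\sum_qy_qy_q'\cot\alpha_q$. Then $H$ is positive definite on $V$, $\det\mathcal K\ne0$, $\im\Omega$ is positive definite, and
\[
\det\big(H(\ell_i,\ell_j)\big)=\frac{|\det\mathcal K|^2\det\im\Omega}{2^k\prod_T\im z_T''}.
\]
\end{lemma}

\begin{proof}
Define a real linear isomorphism $\phi:V\to\CC^N$ by
\[
\phi(y)_T=\frac{\omega(y,\nu_T)}{\sqrt{\im z_T''}}=-\frac{y_1+y_2z_T''}{\sqrt{\im z_T''}}.
\]
Substituting $z''=e^{i\alpha_3}\sin\alpha_1/\sin\alpha_2$ gives
\[
\overline{\phi(y)}\cdot\phi(y')=H(y,y')+i\omega(y,y').
\]
So $H$ is positive definite. The vectors $\ell_i,Y_{m_j}$ are independent and span an isotropic space. The Hermitian Gram matrix of their images is therefore real and positive definite. Its determinant is $|\det\mathcal K|^2/\prod_T\im z_T''$.

Let $\mu_j$ and $\lambda_j$ be the projections of $\phi(Y_{m_j})$ and $\phi(Y_{l_j})$ to the Hermitian complement of $\CC\,\phi(L)$. Since $Y_{m_j},Y_{l_j}\in L^\omega$, the projection subtracts elements of $\phi(L)$. Hence the Gram matrix $\Gamma$ of the $\mu_j$ is real, and $\im(\overline{\mu_i}\cdot\lambda_j)=2\delta_{ij}$. By \eqref{Omega}, $\lambda_i=\sum_j\Omega_{ij}\mu_j$. It follows that $\im\Omega=2\Gamma^{-1}$. The full Gram determinant is $\det(H(\ell_i,\ell_j))\det\Gamma$, which gives the formula.
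\end{proof}

\section{Extension of the KLV partition function}\label{secext}

Let $\Pi(X)$ be the set of $\alpha\in\mathcal P$ such that, for every quad type $\square$, some point of $\alpha+L$ is positive on $\square$. It is open and convex, and contains every positive $\alpha$. A generalized angle structure lies in $\Pi(X)$ exactly when its holonomy lies in $\Theta(X)$.

Call a function $x\ge0$ on the quads \emph{normal} if $x\cdot\ell=0$ for all $\ell\in L$ and $x$ is nonzero on at most one quad of each tetrahedron. These are the matching and compatibility conditions for spun-normal surfaces. By linear programming duality,
\begin{equation}\label{dual}
\alpha\in\Pi(X)\iff x\cdot\alpha>0\text{ for every normal }x\neq0.
\end{equation}

\subsection{The squared norm property}
We describe \eqref{KLV} as a symplectic reduction. This is a coordinate-free form of the argument in \cite{W}; the point of view is also that of \cite{Di}. For one tetrahedron, put
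\[
(U(y)g)(t)=e^{i\pi(y_2-y_3)(t+y_1/2)}g(t+y_1).
\]
Tensor products give unitary operators $U(y)$ on $L^2(\RR^N)$ for $y\in V$, with
\[
U(y)U(y')=e^{i\pi\omega(y,y')}U(y+y').
\]
Fix a Schr\"odinger representation $U_\partial$ of $H^1(\TT;\RR)$ on $L^2(\RR^k)$ for the form \eqref{boundaryform}. This choice does not involve $X$.

\begin{lemma}\label{reduction}
There is a continuous linear map $R:\mathscr S(\RR^N)\to\mathscr S(\RR^k)$ of Schwartz spaces such that $RU(y)=U_\partial(y)R$ for $y\in L^\omega$, and
\[
\int_L\langle U(y)g,h\rangle\,dy=\langle Rg,Rh\rangle.
\]
\end{lemma}

\begin{proof}
Complete $\ell_1,\dots,\ell_{N-k}$, together with lifts of a symplectic basis of $L^\omega/L$, to a symplectic basis of $V$. A metaplectic operator carries $U$ to the Schr\"odinger representation for this basis. It is unitary and preserves the Schwartz space. In the new variables $(t',t'')\in\RR^{N-k}\times\RR^k$, the vector $\sum c_i\ell_i$ acts as multiplication by $e^{2\pi ic\cdot t'}$, and the lifts act on $t''$ by $U_\partial$. Let $R$ be restriction to $t'=0$. The integral formula is Fourier inversion.
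\end{proof}

Parametrize complex angles by $\zeta=\frac\pi3+\frac{i\pi}Qw$ with $w\in V_\CC$. Let $\psi(t)=S_b(Q/6+it)$. The formula for $U$ makes sense for complex arguments when applied to analytic functions, and we set
\[
\psi_w(t)=\big(U(w/2)\psi\big)(t)=e^{\frac{i\pi}2(w_2-w_3)(t+w_1/4)}\,S_b\Big(\frac{Q\zeta_1}{2\pi}+it\Big).
\]
This function has no pole on $\RR$ if $\Re\zeta_1>0$. By \eqref{Sbgrowth}, locally uniformly in $w$,
\begin{equation}\label{ends}
\psi_w(t)=O\big(e^{-Q|t|\Re\zeta_2}\big)\quad(t\to-\infty),\qquad
\psi_w(t)=O\big(e^{-Qt\Re\zeta_3}\big)\quad(t\to+\infty).
\end{equation}
When $\Re\zeta$ is positive, let $\Psi_w$ be the tensor product of the $\psi_w$ over the tetrahedra, and let $J(w)=R\Psi_w$. For real $y$ we have
\begin{equation}\label{shift}
\Psi_{w+y}=e^{-i\pi\omega(y,w)/4}\,U(y/2)\Psi_w.
\end{equation}
Formula \eqref{fourier} says that $\prod_qS_b(Q\zeta_q/\pi)=\langle\Psi_w,\Psi_{-\bar w}\rangle$. By \eqref{shift}, the integrand of \eqref{KLV} at the angles $\zeta$ is $\langle U(y)\Psi_w,\Psi_{-\bar w}\rangle$. Lemma \ref{reduction} therefore gives
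\begin{equation}\label{norm}
W_b(X,\zeta)=\langle J(w),J(-\bar w)\rangle.
\end{equation}

\subsection{Analytic continuation}
Each of the three angles controls a different feature of $\psi_w$: its poles, its left end and its right end. The next lemma separates them.

\begin{lemma}\label{split}
For every $A>0$ there is a decomposition $\psi=\psi^1+\psi^2+\psi^3$ such that $w\mapsto U(w/2)\psi^q$ is holomorphic with values in $\mathscr S(\RR)$ on the region
\[
\Re\zeta_q>0,\qquad|\Re\zeta_1|,\ |\Re\zeta_2|,\ |\Re\zeta_3|<A.
\]
\end{lemma}

\begin{proof}
Choose a closed horizontal strip containing, for all $w$ with $|\Re\zeta_1|<A$, the unit neighborhood of the line $\RR+w_1/2$. The function $\psi$ has finitely many poles in the strip, all with $\im t\ge Q/6$. Let $r(t)$ be the sum of the principal parts of $e^{t^2}\psi(t)$ at these poles. With $\chi(t)=\int_{-\infty}^te^{-\pi s^2}ds$, put
\[
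\psi^1=e^{-t^2}r,\qquad\psi^2=(1-\chi)(\psi-\psi^1),\qquad\psi^3=\chi\,(\psi-\psi^1).
\]
The function $\psi^1$ has Gaussian decay at both ends of the strip. Its poles lie above $\RR+w_1/2$ when $\Re\zeta_1>0$. The functions $\psi^2$ and $\psi^3$ are holomorphic in the strip. The function $U(w/2)\psi^2$ has Gaussian decay at $+\infty$, and by \eqref{ends} it decays exponentially at $-\infty$ when $\Re\zeta_2>0$. The same holds for $\psi^3$ with the ends exchanged. All bounds are locally uniform in $w$, so Cauchy's estimates give the bounds for the derivatives and holomorphy in $\mathscr S(\RR)$.
\end{proof}

\begin{proposition}\label{extension}
The map $J$ extends holomorphically, with values in $\mathscr S(\RR^k)$, to the region $\Re\zeta\in\Pi(X)$. Hence \eqref{norm} extends $W_b(X,\cdot)$ holomorphically to $\Pi(X)+iV$. This extension is invariant under translation by $L_\CC$.
\end{proposition}

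\begin{proof}
Take $A>\pi$ and apply Lemma \ref{split} in each tetrahedron. This writes $J=\sum_\square J^\square$ as a sum over quad types. The term $J^\square$ is holomorphic when $\Re\zeta$ lies in the convex open set
\[
\Pi^A_\square=\{\alpha\in\mathcal P:\ \alpha_q>0\text{ for }q\in\square,\quad|\alpha_q|<A\text{ for all }q\}.
\]
Relation \eqref{shift} holds for each term. Since $RU(\ell)=R$ for $\ell\in L$, we get $J^\square(w+\ell)=e^{-i\pi\omega(\ell,w)/4}J^\square(w)$.

Choose a linear projection $P:V\to L$. As $L$ is isotropic, the holomorphic function $e^{i\pi\omega(Pw,w)/4}J^\square(w)$ is invariant under $L$. Its domain is convex, so it is constant on the intersection of that domain with each coset of $L_\CC$. Thus $J^\square$ extends to $\Re\zeta\in\Pi_\square^A+L$, and $J$ extends to $\Re\zeta\in\bigcap_\square(\Pi^A_\square+L)$. These sets are convex, contain all positive angles, and increase to $\Pi(X)$ as $A\to\infty$. The extensions agree by the identity theorem.

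Finally, \eqref{KLV} is visibly invariant under $\zeta\mapsto\zeta+i\ell$. The last claim follows by analytic continuation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmext}]
Restrict the extension to $\pi f+L^\omega_\CC$. By $L_\CC$-invariance it depends only on the holonomy. This defines $W_b(X;\cdot)$ and proves (1).

For $\theta\in\Theta(X)$, choose a generalized angle structure with holonomy $\theta$, and let $J_b(X;\theta)$ be the corresponding value $J(w)$. Here $-\bar w=w$, so \eqref{norm} gives (2). By \eqref{shift} and analytic continuation,
\[
J(w+y)=e^{-i\pi\omega(y,w)/4}\,U_\partial(y/2)J(w)\qquad(y\in L^\omega).
\]
Substituting in \eqref{norm}, we obtain
\begin{equation}\label{coefficient}
W_b(X;\theta+i\eta)=\big\langle U_\partial(Q\eta/\pi)J_b(X;\theta),\,J_b(X;\theta)\big\rangle\qquad(\eta\in H^1(\TT;\RR)).
\end{equation}
These matrix coefficients determine the rank one operator $\langle\cdot,J_b\rangle J_b$. So $W_b(X;\cdot)$ determines $J_b(X;\theta)$ up to a phase.

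For (3), let $X'$ be the triangulation with the extra edge $e$. The set
\[
\mathcal P_e\cap\Pi(X')\cap\mathrm{pr}^{-1}\Pi(X)
\]
is convex and open in $\mathcal P_e$. It contains the positive points of $\mathcal P_e$, and such points exist: take $a_i=c_i=\pi/6$. By Theorem \ref{KLVthm} and the identity theorem, $W_b(X',\zeta)=W_b(X,\mathrm{pr}\,\zeta)$ on the whole tube over this set. The set contains every generalized angle structure on $X'$ with holonomy in $\Theta(X)\cap\Theta(X')$. This proves the claim for $W_b$, and \eqref{coefficient} gives the claim for $J_b$.
\end{proof}

A 2--3 move can destroy all angle structures, but one such move never destroys admissibility. The analogous fact for 1-efficiency is \cite[Lemma 7]{Ha1}.

\begin{proposition}\label{neighbor}
If $X$ has an angle structure with holonomy $\theta$, then every triangulation obtained from $X$ by one 2--3 move is admissible at $\theta$.
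\end{proposition}

\begin{proof}
Lift the angle structure to $\mathcal P_e$. Then $a_i+c_j>0$ for $i\ne j$. For $\{i,j,h\}=\{1,2,3\}$, the angle at $e$ is $\pi-a_i-c_i=(a_j+c_h)+(a_h+c_j)>0$. The multiples of $Y(e)$ add a number $t$ to all $a_i$, subtract it from all $c_i$, and change nothing else. A quad type selects $a_i$ for $i\in I$ and $c_j$ for $j\in I'$, with $I$ and $I'$ disjoint. So there is a $t$ with $\max_I(-a_i)<t<\min_{I'}c_j$, and it makes all selected angles positive.
\end{proof}

\section{A canonical class of triangulations}\label{seccan}

This section adapts the regular subdivisions and bridges of \cite[Section 6]{GHRS}. We use only bridges that come from straight segments of heights. This lets us avoid 0--2 moves.

\subsection{Regular triangulations and bridges}
Let $\mathcal D$ be a finite face-to-face decomposition of $M$ into convex ideal polyhedra. Represent the ideal vertices equivariantly by light vectors in $\RR^{3,1}$. The cells become polyhedral cones, and the face pairings become linear. A \emph{height} on a cell or face is a real function $h$ on its vertices. It determines a \emph{regular subdivision}, whose pieces are spanned by the contact sets of $h$ with the linear functions below it. We use the following standard facts \cite{GKZ,DRS}.
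\begin{itemize}
\item On a face of a cell, the regular subdivision is the one given by the restricted height.
\item The heights form a complete fan, the secondary fan, whose open chambers correspond to the regular triangulations. Crossing a wall performs a flip supported on a circuit, that is, on a minimal linearly dependent set of vertices.
\item For a convex polygon, a cone of codimension two corresponds either to two quadrilaterals with disjoint interiors or to a pentagon. In the second case the transverse fan has five rays, with at least two in every open half-plane.
\item For small $\delta>0$, the subdivision given by $h^0+\delta h^1$ is obtained by subdividing each piece for $h^0$ according to $h^1$.
\end{itemize}

Choose a regular triangulation of each cell of $\mathcal D$. Each face receives two triangulations, one from either side. Choose heights $g^-$ and $g^+$ in the corresponding open chambers, so that the segment $[g^-,g^+]$ misses all cones of codimension at least two. The walls crossed by the segment give a sequence of diagonal flips. Insert one flat tetrahedron for each flip, layered in this order; we call this a \emph{bridge}. The result is an ideal triangulation of $M$. Let $\mathcal R(\mathcal D)$ be the set of triangulations obtained in this way.

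\begin{lemma}\label{bridgeadm}
Every $X\in\mathcal R(\mathcal D)$ is admissible at $0$. The same is true if the cells are cut into geodesic ideal tetrahedra that meet face to face except along one quadrilateral, whose interior lies inside a cell, and one flat tetrahedron is inserted there.
\end{lemma}

\begin{proof}
Give the geodesic tetrahedra their dihedral angles. Give each flat tetrahedron the angle $\pi$ on its two diagonals and $0$ on its sides. This is a partially flat angle structure $\alpha^0$. Collapsing the flat tetrahedra recovers the Euclidean structures on the cusp tori, so its holonomy is zero; compare \cite{PW}.

By \eqref{dual}, we must show that a normal $x$ with $x\cdot\alpha^0=0$ vanishes. Such an $x$ is supported on the quads of angle $0$ in the flat tetrahedra. List the flat tetrahedra, starting with the one inside a cell if there is one, and then running through each bridge in order. Suppose $x\neq0$, and let $T$ be the first tetrahedron on which it is nonzero. Let $e$ be the diagonal that $T$ covers. It occurs once in $T$. Every other tetrahedron incident to $e$ is either geodesic or earlier in the list. If quad $1$ of $T$ has angle $\pi$, the equation $x\cdot Y(e)=0$ therefore reads $x_2=x_3$ on $T$. At most one of these is nonzero, so both vanish. This is a contradiction.
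\end{proof}

\begin{proposition}\label{connected}
Any two members of $\mathcal R(\mathcal D)$ are joined by 2--3 and 3--2 moves through triangulations admissible at $0$.
\end{proposition}

\begin{proof}
First keep the triangulations of the cells fixed and change one bridge. Move $(g^-,g^+)$ along a generic path in the product of their chambers. The flip sequence changes only when the segment passes through a cone of codimension two. For two quadrilaterals, two commuting flips change order, and the layered triangulation is unchanged. For a pentagon, the segment crosses two rays of the transverse fan on one side and three on the other. Two flips are exchanged for three, which is a 2--3 move.

Next move the height on one cell across a wall. All vertices are extreme and no three are collinear, so there are three kinds of circuit.

(a) \emph{Five vertices, no four coplanar.} The flip is a 2--3 or 3--2 move inside the cell.

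(b) \emph{Four coplanar vertices, not in a face.} The flip changes the diagonal of the common base of two pyramids. Replace the two tetrahedra of one pyramid by the two with the other diagonal, together with a flat tetrahedron on the base. This is a 2--3 move. A 3--2 move then removes the flat tetrahedron and changes the second pyramid. The intermediate triangulation is of the second kind in Lemma \ref{bridgeadm}.

(c) \emph{Four vertices in a face.} The flip changes the diagonal of the base of one pyramid, and so changes the triangulation of that face from one side. Take a generic point $g$ of the corresponding wall in the secondary fan of the face, and a generic $g^+$ for the other side. Take $g_1^-$ and $g_2^-$ close to $g$ on opposite sides of the wall. One of the segments $[g_i^-,g^+]$ begins by crossing that wall. After this, both segments cross the same walls in the same order. So one triangulation contains the pyramid with one diagonal. The other contains the pyramid with the other diagonal and an extra flat tetrahedron on its base. They differ by a 2--3 move.

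In each case the remaining bridges are kept. A generic path of heights joins any two chambers, and we may treat one cell at a time. All triangulations met are admissible at $0$ by Lemma \ref{bridgeadm}.
\end{proof}

\subsection{Refinement}
Heights $h^0_P$ on the cells $P$ of $\mathcal D$ are \emph{compatible} if, on each face, the two restrictions differ by a linear function. The regular subdivisions then match and form a decomposition $\mathcal D'$, which we call a \emph{regular refinement} of $\mathcal D$.

\begin{lemma}\label{refine}
If $\mathcal D'$ is a regular refinement of $\mathcal D$, then $\mathcal R(\mathcal D)\cap\mathcal R(\mathcal D')\ne\emptyset$.
\end{lemma}

\begin{proof}
Choose generic heights $h^1_P$, and triangulate $P$ by $h^0_P+\delta h^1_P$ with $\delta>0$ small. On each face of $\mathcal D$, use the bridge with $g^\pm=h^0+\delta g_1^\pm$. Here $g_1^\pm$ are small generic perturbations of the two restrictions of the heights $h^1_P$. This gives a member of $\mathcal R(\mathcal D)$.

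Each cell of $\mathcal D'$ inside $P$ is triangulated regularly by $h^1_P$. On a face of $\mathcal D'$ interior to $P$ the two triangulations agree, and we use the empty bridge. On a face of $\mathcal D$, every flip takes place within one face of $\mathcal D'$. The flips within that face are those of the restricted segment $[g_1^-,g_1^+]$. So the triangulation also lies in $\mathcal R(\mathcal D')$.
\end{proof}

\begin{definition}
Let $\mathcal D_0$ be the Epstein--Penner decomposition \cite{EP} for cusp neighborhoods of equal volume. Then $\mathcal C(M)$ is the component containing $\mathcal R(\mathcal D_0)$ in the graph of triangulations admissible at $0$.
\end{definition}

This is well defined by Proposition \ref{connected}. The dimension count in the next proof is due to Ge \cite{Ge}.

\begin{proposition}\label{geometric}
The class $\mathcal C(M)$ contains a geometric triangulation of the complete structure.
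\end{proposition}

\begin{proof}
Let a cell $P$ of a decomposition have $n_P$ vertices and $f_P$ faces, and let a face $F$ have $n_F$ vertices. Modulo linear functions on the cells, the compatible heights form a vector space. By Euler's formula its dimension is at least
\[
\sum_P(n_P-4)-\sum_F(n_F-3)=\frac12\sum_P(f_P-4).
\]
So there is a proper regular refinement unless all cells are tetrahedra. No vertices are added, so repeated refinement of $\mathcal D_0$ ends at a geometric triangulation $X_0$. We have $\mathcal R(X_0)=\{X_0\}$. Proposition \ref{connected} and Lemma \ref{refine}, applied at each step, give $X_0\in\mathcal C(M)$.
\end{proof}

\begin{remark}\label{nongeom}
By Proposition \ref{neighbor}, a 2--3 move on $X_0$ stays in $\mathcal C(M)$. If the result is still geometric, two of the three new tetrahedra form a bipyramid with an angle greater than $\pi$ at the new edge. A second 2--3 move there gives a member of $\mathcal C(M)$ with a negatively oriented tetrahedron.
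\end{remark}

\section{Asymptotics of KLV partition functions}\label{secasym}

\subsection{The potential function}
Let $\alpha^0$ be as in Theorem \ref{thmasym}, so that $\alpha^0\in\Pi(X)$. Let $\mathcal F$ be the set of its flat tetrahedra, numbered so that their angles are $(\pi,0,0)$. On these tetrahedra the integrand of \eqref{KLV} is singular, so we first expand it by \eqref{fourier}.

For $\alpha$ near $\alpha^0$ and $\xi=(y,t)\in L\times\RR^{\mathcal F}$, put $\zeta=\alpha+iy$. On a flat tetrahedron put $p=\zeta_1/2-it_T$ and $\tilde p=\zeta_1/2+it_T$. Define
\[
\Phi_\alpha(\xi)=\sum_{T\notin\mathcal F}\sum_{q=1}^3\Lambda(\zeta_q)+\sum_{T\in\mathcal F}\Big(\Lambda(p)+\Lambda(\tilde p)-t_T(\zeta_2-\zeta_3)\Big).
\]
Let $d=N-k+|\mathcal F|$. Rescaling all integration variables by $\pi b$, we get for positive $\alpha$
\begin{equation}\label{integral}
W_b(X,\alpha)=(\pi b)^{-d}\int_L\int_{\RR^{\mathcal F}}\exp\Big(-\frac{\Phi_\alpha(\xi)}{\pi b^2}+a_{\alpha,b}(\xi)\Big)\,dt\,dy.
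\end{equation}
The double sine functions in the integrand have arguments $(\zeta_q+b^2\alpha_q)/\pi b$ on the non-flat tetrahedra. On the flat ones the arguments are $(p+b^2\alpha_1/2)/\pi b$ and $(\tilde p+b^2\alpha_1/2)/\pi b$.

Let $\alpha$ be complex and close to $\alpha^0$, let $|\im\xi|$ be small, and let $b$ be small. Then all arguments of $\Lambda$ stay in a closed substrip of $0<\Re x<\pi$. By Lemma \ref{semiclassical}, the following hold in this region.
\begin{itemize}
\item The functions $\Phi_\alpha$ and $a_{\alpha,b}$ are holomorphic in $(\alpha,\xi)$, and $a_{\alpha,b}$ has a locally uniform expansion in powers of $b^2$.
\item The second derivatives of $\Phi_\alpha$ in $\xi$ are bounded.
\item The functions $a_{\alpha,b}$, $\nabla_\xi\Phi_\alpha$ and $\nabla_\alpha\Phi_\alpha$ are $O(1+|\xi|)$.
\end{itemize}
We write $\Phi=\Phi_{\alpha^0}$ and $\nabla=\nabla_\xi$.

\begin{lemma}\label{minimum}
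For real $\xi$ we have $\Re\Phi(\xi)\ge\Vol(\alpha^0)$. Equality holds exactly on the subspace $\mathcal N$ where $y$ vanishes on all non-flat tetrahedra. Moreover $\Re\Phi=A+O(1)$, where $A\ge0$ is continuous, positively homogeneous of degree one, and zero exactly on $\mathcal N$.
\end{lemma}

\begin{proof}
A flat tetrahedron contributes nothing to $\Re\Phi$, since $\Lambda$ is imaginary on $\pi/2+i\RR$. A non-flat tetrahedron with angles $\alpha$ contributes $h(y)=\sum_q\Re\Lambda(\alpha_q+iy_q)$. The derivative of the $q$-th term is $\arg\sin(\alpha_q+iy_q)$. It tends exponentially fast to $\pm(\pi/2-\alpha_q)$ as $y_q\to\pm\infty$. Hence
\[
h(y)=\sum_q(\pi/2-\alpha_q)|y_q|+O(1).
\]
After cyclic renumbering we may assume $|y_1|=|y_2|+|y_3|$. The sum is then $\alpha_3|y_2|+\alpha_2|y_3|$. This gives $A$, and shows that $h$ attains its minimum on the plane $\sum y_q=0$.

At a critical point of $h$, the three numbers $\sin\zeta_q$ have the same argument. The identity
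\[
2\sin\zeta_2\sin\zeta_3\cos\zeta_1=\sin^2\zeta_2+\sin^2\zeta_3-\sin^2\zeta_1
\]
and its cyclic versions then show that each $\cos\zeta_q$ is real. Since $\im\cos\zeta_q=-\sin\alpha_q\sinh y_q$, we get $y=0$.
\end{proof}

\subsection{Geometry of the critical point equations}
We attach to $\xi$ two vectors $Z,\tilde Z$ of logarithmic shapes. On a non-flat tetrahedron, put
\[
Z=\dd\log\sin\zeta+i\zeta,\qquad\tilde Z=\dd\log\sin\zeta-i\zeta.
\]
On a flat tetrahedron, put
\begin{align*}
Z&=\Big(2ip,\ -\log(2\sin p)+i\big(\tfrac\pi2-p\big),\ \log(2\sin p)+i\big(\tfrac\pi2-p\big)\Big),\\
\tilde Z&=\Big(-2i\tilde p,\ -\log(2\sin\tilde p)-i\big(\tfrac\pi2-\tilde p\big),\ \log(2\sin\tilde p)-i\big(\tfrac\pi2-\tilde p\big)\Big).
\end{align*}
In all cases the exponentials of the three entries have the form $(z,z',z'')$. Let $\Delta=Z-\tilde Z-2i\zeta\in V_\CC$. It vanishes on the non-flat tetrahedra, and $\Delta_1=0$ on the flat ones. Differentiating $\Phi$ and using \eqref{pairing} gives
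\begin{equation}\label{gradient}
\partial_{t_T}\Phi=\frac{\Delta_2-\Delta_3}{2i}\quad(T\in\mathcal F),\qquad
\partial_\ell\Phi=\frac i2\,\omega(\ell,Z+\tilde Z)\quad(\ell\in L).
\end{equation}
So the critical point equations are
\begin{equation}\label{critical}
Z-\tilde Z=2i\alpha^0-2y,\qquad Z+\tilde Z\in L^\omega_\CC.
\end{equation}

\begin{lemma}\label{critpoints}
If $\alpha^0$ has no realization, then $\Phi$ has no critical point in $\mathcal N$. Under the hypotheses of Theorem \ref{thmasym}\textup{(2)}, it has exactly one critical point $\xi^0$ in $\mathcal N$, and $\xi^0$ is nondegenerate.
\end{lemma}

\begin{proof}
On $\mathcal N$ we have $\im Z=-\im\tilde Z=\alpha^0$. Since $L\subset L^\omega$, equations \eqref{critical} put both $\Re Z$ and $\Re\tilde Z$ in $L^\omega$. So $Z$ and the complex conjugate of $\tilde Z$ are realizations. If both equal $\mathbf z^0$, then $y=0$ and $t_T=\frac12\log|z^0_T|$. Conversely, this point satisfies \eqref{critical}.

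A null vector of the Hessian at $\xi^0$ gives tangent vectors $\dot Z$ at $\mathbf z^0$ and $\dot{\tilde Z}$ at $\overline{\mathbf z^0}$. Their difference lies in $L_\CC$ and their sum lies in $L^\omega_\CC$. Both therefore lie in $L^\omega_\CC$, and they have the same holonomies $(\dot u,\dot v)$. By \eqref{Omega}, $\dot v=\Omega\dot u=\overline\Omega\dot u$, so $\dot u=0$. Since $\det\mathcal K\ne0$, we get $\dot Z=\dot{\tilde Z}=0$. The null vector is therefore zero.
\end{proof}

Admissibility enters through the next lemma, which excludes critical points at infinity. Put $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.

\begin{lemma}\label{growth}
For each $\delta>0$ there are $c,c'>0$ such that, for all real $\xi$,
\[
\Re\Phi(\xi)+\frac\delta2\,\frac{|\im\nabla\Phi(\xi)|^2}{\langle\xi\rangle}\ \ge\ c|\xi|-c'.
\]
\end{lemma}

\begin{proof}
On a flat tetrahedron, with $\varrho=2t_T-y_1$,
\[
\Re Z=\big(\varrho,\,-\log(1+e^\varrho),\,\log(1+e^{-\varrho})\big)=-\dd x+O(1),
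\]
where $x=(0,\max(-\varrho,0),\max(\varrho,0))$. Likewise $\Re\tilde Z=-\dd\tilde x+O(1)$, where $\tilde x$ is defined using $2t_T+y_1$. On a non-flat tetrahedron both real parts are $\dd|y|+O(1)$, and there we set $x=\tilde x=0$. By \eqref{gradient}, $\im\nabla\Phi=B+O(1)$ with $B$ continuous and positively homogeneous of degree one. It suffices to show that $A$ and $B$ have no common zero except $\xi=0$.

At a common zero, $\xi\in\mathcal N$, and \eqref{gradient} gives
\[
\dd x-\dd\tilde x=2y\in L,\qquad\dd x+\dd\tilde x\in L^\omega.
\]
So $\dd x$ and $\dd\tilde x$ lie in $L^\omega$. By \eqref{pairing}, $x$ and $\tilde x$ are normal. They are supported where $\alpha^0$ vanishes, so \eqref{dual} forces $x=\tilde x=0$. Then $y=0$ and $t=0$.
\end{proof}

\subsection{Deformation of the contour}
Let $\mathbf n(\xi)=-\im\nabla\Phi(\xi)/\langle\xi\rangle$ for real $\xi$. This vector field is bounded and has bounded derivatives. The second derivatives of $\Phi$ are bounded, so for small $\delta>0$ Taylor's formula gives
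\begin{equation}\label{ascent}
\Re\Phi\big(\xi+i\delta\mathbf n(\xi)\big)\ge\Re\Phi(\xi)+\frac\delta2\,\frac{|\im\nabla\Phi(\xi)|^2}{\langle\xi\rangle}.
\end{equation}
Fix such a $\delta$, and let $\Sigma$ be the contour $\{\xi+i\delta\mathbf n(\xi)\}$.

\begin{proposition}\label{contour}
For all $\alpha$ in a neighborhood of $\alpha^0$ in $\mathcal P$ and all small $b$,
\[
W_b(X,\alpha)=(\pi b)^{-d}\int_\Sigma\exp\Big(-\frac{\Phi_\alpha}{\pi b^2}+a_{\alpha,b}\Big)\,d\xi,
\]
where the left side is the extension in Proposition \ref{extension}.
\end{proposition}

\begin{proof}
By \eqref{ascent} and Lemma \ref{growth}, $\Re\Phi_\alpha$ grows linearly on $\Sigma$, uniformly for complex $\alpha$ near $\alpha^0$. For small $b$ the integral therefore converges absolutely and is holomorphic in $\alpha$. It suffices to prove the identity for positive $\alpha$, since these form an open set accumulating at $\alpha^0$.

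Insert the holomorphic factor $\exp(-\varepsilon_1\,y\cdot y-\varepsilon_2\,t\cdot t)$ in \eqref{integral}. The rest of the integrand grows at most exponentially, so Stokes' theorem moves the contour to $\Sigma$. Let $\varepsilon_2\to0$ and then $\varepsilon_1\to0$. On the real contour the limit is $W_b(X,\alpha)$, by the absolute convergence of \eqref{fourier} and \eqref{KLV}. On $\Sigma$ we use dominated convergence.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thmasym}]
(1) By Lemma \ref{minimum} and \eqref{ascent}, $\Re\Phi\ge\Vol(\alpha^0)$ on $\Sigma$. Equality requires $\xi\in\mathcal N$ and $\im\nabla\Phi(\xi)=0$. On $\mathcal N$ we also have $\Re\nabla\Phi=0$, because $\Re\Phi$ is minimal there. So equality holds exactly at the critical points in $\mathcal N$. Since $\Re\Phi$ grows linearly on $\Sigma$, it attains its minimum, and Proposition \ref{contour} gives
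\[
\limsup_{b\to0}\pi b^2\log W_b(X;\theta_0)\le-\min_\Sigma\Re\Phi.
\]
Now apply Lemma \ref{critpoints}.

(2) We proceed in three steps.

\emph{Step 1: existence of an expansion.} The minimum of $\Re\Phi$ on $\Sigma$ is attained only at $\xi^0$. This minimum is nondegenerate. Indeed, suppose that the Hessian of the right side of \eqref{ascent} vanishes on a real vector $\dot\xi$. Since $\Re\Phi''(\xi^0)$ is positive semidefinite, both $\Re\Phi''(\xi^0)\dot\xi$ and $\im\Phi''(\xi^0)\dot\xi$ vanish. So $\dot\xi=0$ by Lemma \ref{critpoints}.

For $\alpha$ near $\alpha^0$, the function $\Phi_\alpha$ has a unique critical point $\xi^\alpha$ near $\xi^0$, analytic in $\alpha$. Deform $\Sigma$ by translating a small fixed neighborhood of $\xi^0$ by $\xi^\alpha-\xi^0$, using a cutoff. On the new contour, $\Re\Phi_\alpha$ has a unique and nondegenerate minimum at $\xi^\alpha$. The saddle point method gives, uniformly in $\alpha$,
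\begin{equation}\label{expansion}
W_b(X,\alpha)\sim e^{-\Phi_\alpha(\xi^\alpha)/\pi b^2}\big(C_0(\alpha)+C_1(\alpha)b^2+\cdots\big).
\end{equation}
The coefficients are analytic in $\alpha$, and $C_0\neq0$. The factor $b^{-d}$ is cancelled by the Gaussian integral.

\emph{Step 2: the positive case.} Let $\alpha\in\mathcal P$ be any positive point whose shapes satisfy $\Re Z\in L^\omega$. We do not require the edge sums to be $2\pi$. Use \eqref{integral} with $\mathcal F=\emptyset$. By \eqref{gradient}, $y=0$ is a critical point. The Hessian there is the form $H$ of Lemma \ref{hessian}. By the proof of Lemma \ref{minimum}, it is the unique minimum of the real part, which grows linearly. Lemma \ref{semiclassical} and Laplace's method give
\[
W_b(X,\alpha)=e^{-\Vol(\mathbf z)/\pi b^2}\,\frac{2^{(N-k)/2}\prod_q(2\sin\alpha_q)^{\alpha_q/\pi-1/2}}{\sqrt{\det(H(\ell_i,\ell_j))}}\,\big(1+O(b^2)\big).
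\]
Substitute Lemma \ref{hessian} and the relations
\[
|z|=\frac{\sin\alpha_2}{\sin\alpha_3},\qquad|z''|=\frac{\sin\alpha_1}{\sin\alpha_2},\qquad\im z''=\frac{\sin\alpha_1\sin\alpha_3}{\sin\alpha_2}.
\]
The powers of $2$ cancel. By \eqref{tau}, the leading coefficient is
\begin{equation}\label{leading}
\frac{\prod_T|z_T''|^{\alpha_1/\pi}\,|z_T|^{-\alpha_3/\pi}}{|\det\mathcal K|\sqrt{\det\im\Omega}}
=\frac{\exp\big(\frac1\pi\,\omega(\Re Z,\,\im Z-\pi f)\big)}{|\tau(\mathbf z)|\sqrt{|\det\im\Omega(\mathbf z)|}}.
\end{equation}

\emph{Step 3: continuation through the flat shapes.} Continue $Z$ analytically from $\mathbf z^0$, where $\im Z=\alpha^0$. Consider the map
\[
\mathbf z\longmapsto(\Re Z\bmod L^\omega,\ \im Z\bmod L)\in V/L^\omega\times\mathcal P/L
\]
between spaces of real dimension $2N$. Its derivative at $\mathbf z^0$ is injective, by the last paragraph of the proof of Lemma \ref{critpoints} with $\dot{\tilde Z}$ the conjugate of $\dot Z$. So the equation $\Re Z\in L^\omega$ defines a manifold $\mathcal M$ near $\mathbf z^0$. For $\alpha$ near $\alpha^0$ there is a unique nearby point $\mathbf z(\alpha)\in\mathcal M$ with $\im Z\in\alpha+L$, and it is real analytic in $\alpha$.

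Consider the tangent vector with $\dot z_T=i$ on the flat tetrahedra and $\dot z_T=0$ on the others. The flat shapes are real, so $\Re\dot Z=0$, and the vector is tangent to $\mathcal M$. Hence the set of $\alpha$ for which $\mathbf z(\alpha)$ is positively oriented is open and accumulates at $\alpha^0$. On this set $W_b(X,\alpha)=W_b(X,\im Z)$ by $L$-invariance, and Step 2 applies. Comparing with \eqref{expansion}, we find that $\Phi_\alpha(\xi^\alpha)=\Vol(\mathbf z(\alpha))$, and that $C_0(\alpha)$ is the right side of \eqref{leading}. Both identities are between real analytic functions of $\alpha$. They therefore hold in a full neighborhood of $\alpha^0$.

Now let $\alpha$ be a generalized angle structure with holonomy $\theta$. Then $\mathbf z(\alpha)$ solves the edge equations. The vectors $\Re Z$ and $\im Z-\pi f$ lie in $L^\omega$, and their holonomies are the real and imaginary parts of $(u_j,v_j)$. By \eqref{boundaryform},
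\[
\omega(\Re Z,\,\im Z-\pi f)=\frac12\sum_j\im(\overline{u_j}v_j).
\]
This proves \eqref{mainformula}.

(3) Positively oriented shapes are determined by their arguments, and Lemma \ref{hessian} gives the other two conditions. Suppose instead that $\mathbf z^0$ gives the complete structure. Every realization has volume $\Vol(\alpha^0)=\Vol(M)$, so it equals $\mathbf z^0$ by volume rigidity. We have $\tau(\mathbf z^0)=\pm\mathrm{Tor}(M,\rho_0,\boldsymbol m)\neq0$. Finally, $\Omega(\mathbf z^0)$ is the diagonal matrix of cusp shapes \cite{NZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thminv}]
Join $X$ to $X'$ by a finite path in $\mathcal C(M)$. The triangulations on the path are all admissible on a common neighborhood of $0$. By Theorem \ref{thmext}(3), $W_b(X;\cdot)=W_b(X';\cdot)$ there. The equality extends to the convex set $\Theta(X)\cap\Theta(X')$ by analyticity. So these functions define one function $W_b(M;\cdot)$ on $\bigcup_{X\in\mathcal C(M)}\Theta(X)$.

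By Mostow--Prasad rigidity, an orientation-preserving homeomorphism $M\to M'$ is homotopic to an isometry. The isometry induces the same map on peripheral cohomology and carries $\mathcal C(M)$ to $\mathcal C(M')$. Hence $W_b(M;\cdot)$ is a topological invariant.

For the asymptotics, apply Theorem \ref{thmasym} to the triangulation of Proposition \ref{geometric}. At $\theta=0$ we have $u_j=v_j=0$, $\Omega=\operatorname{diag}(\sigma_1,\dots,\sigma_k)$ and $\tau=\pm\mathrm{Tor}(M,\rho_0,\boldsymbol m)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corcasson}]
The upper bound is Theorem \ref{thmasym}(1). Let $\theta$ be the holonomy of $\alpha$. By \eqref{coefficient} and the spectral theorem, $s\mapsto W_b(X;is\theta)$ is the Fourier transform of a finite positive measure on $\RR$. The function $r\mapsto W_b(X;r\theta)$ is holomorphic on a vertical strip containing $[0,1]$. It is therefore the Laplace transform of that measure on the strip \cite[Theorem 7.1.1]{Lu}. By H\"older's inequality,
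\[
W_b(X;r\theta)\le W_b(X;0)^{1-r}\,W_b(X;\theta)^r\qquad(0<r<1).
\]
Fix $r>0$ so small that Theorem \ref{thminv} gives the asymptotics at $r\theta$. Since $\Vol(\mathbf z(r\theta))\le\Vol(M)$, we obtain
\[
\liminf_{b\to0}\pi b^2\log W_b(X;\theta)\ge\frac{-\Vol(\mathbf z(r\theta))+(1-r)\Vol(M)}r\ge-\Vol(M).
\]
If $\Vol(\alpha)=\Vol(M)$, the inequality in Theorem \ref{thmasym}(1) is an equality, so $\alpha$ has a realization. Its volume is $\Vol(M)$, and by volume rigidity it gives the complete structure.
\end{proof}

\end{document}
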